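\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\al}{\alpha}
\newcommand{\lrar}{\longrightarrow}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}

\begin{document}
\baselineskip=16pt

\title[A reduction of Murre's conjectures]{Murre's conjectures reduce to (A) and (D)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\footnotetext{Mathematics Classification Number: 14C15, 14C25, 14C35, 14K05}
\footnotetext{Keywords: Chow groups, Chow--K\"unneth projectors, Bloch--Beilinson filtration.}

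\begin{abstract}
We prove that two of Murre's four conjectures, taken over all nonsingular complex projective varieties, imply the other two. If Chow--K\"unneth decompositions exist, then the vanishing conjecture (B) and the uniqueness conjecture (C) are equivalent, both amount to the countability of certain Chow groups, and both follow from conjecture (D). The main step is unconditional: a nonzero rational cycle class remains nonzero after exterior product with a very general point of a very general elliptic curve, minus the origin. We also show that, on each individual abelian variety, Beauville's injectivity conjecture implies his vanishing conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a nonsingular complex projective variety of dimension $n$, and write $CH^j(X)$ for its Chow group of codimension $j$ with rational coefficients. Murre \cite{Mu2} proposed the following description of these groups.

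(A) The diagonal is a sum $\Delta_X=\pi_0+\dots+\pi_{2n}$ of orthogonal projectors in $CH^n(X\times X)$ which lift its K\"unneth components.

(B) The projector $\pi_i$ annihilates $CH^j(X)$ if $i>2j$, and also if $i<j$.

(C) The subgroups
$$F^rCH^j(X)=\Ker\pi_{2j}\cap\dots\cap\Ker\pi_{2j-r+1}$$
are the same for all decompositions as in (A).

(D) The subgroup $F^1CH^j(X)$ consists of the homologically trivial classes.

We read (B) and (D) as assertions about every decomposition as in (A); see \S\ref{remarks} for a weaker reading. Jannsen \cite[Theorem 5.2]{Ja2} showed that the four statements, for all $X$, are together equivalent to the existence of the Bloch--Beilinson filtration.

Conjecture (A) is known for surfaces \cite{Mu1} and abelian varieties \cite{De-Mu}, among others. Iyer \cite{Iy1}, \cite{Iy2} studied varieties with a nef tangent bundle, together with the related questions of finite dimensionality \cite{Ki} and of the motivic Hard Lefschetz theorem. For those varieties the remaining difficulty lies with abelian varieties, where (B) and (D) are the vanishing and injectivity conjectures of Beauville \cite{Be}.

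Some relations among the conjectures are known. Statement (B) on $X$ and $X\times X$ gives (C) on $X$, see \cite{Ja2}, \cite[Proposition 2.8]{Vi}. Using a theorem of Xu and Xu \cite{Xu-Xu}, Vial \cite[Theorem 3]{Vi} deduced all four conjectures for motives of abelian type from (D) for all products of curves. That argument adds one curve at a time, and so is confined to motives of abelian type.

Our purpose is to treat arbitrary varieties. We will need three further statements.

(C$_1$) The subgroup $F^1CH^j(X)$ does not depend on the decomposition.

(R) The group $\pi_{2j}CH^j(X)$ is countable.

(E) The Abel--Jacobi map, tensored with $\Q$, is injective on the algebraically trivial part of $\pi_{2j-1}CH^j(X)$.

\begin{theorem}\label{main}
Assume that {\rm (A)} holds for all nonsingular complex projective varieties. Then, each statement being taken over all such varieties,
$$\mathrm{(E)}\Longleftrightarrow\mathrm{(D)}\Longrightarrow\mathrm{(B)}\Longleftrightarrow\mathrm{(C)}\Longleftrightarrow\mathrm{(C_1)}\Longleftrightarrow\mathrm{(R)}.$$
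In particular, the Bloch--Beilinson--Murre conjectures over $\C$ are equivalent to {\rm (A)} and {\rm (D)} alone.
\end{theorem}

In the course of the proof we see that any one of the six statements, with (A), forces finite dimensionality and the motivic Hard Lefschetz theorem. No standard conjecture has to be assumed in addition.

Conjecture (D) concerns only $\pi_{2j}CH^j$, and the problem is to reach the groups $\pi_iCH^j$ with $i>2j$. Exterior product with a zero-cycle of degree zero on a curve lowers $i-2j$ by one. We have to know that it does not kill the given class, although that class has no known invariant which detects it. This is the content of the next result, which involves no conjecture.

\begin{theorem}\label{inj}
Let $X$ be a nonsingular complex projective variety and $0\neq\al\in CH^j(X)$. For every elliptic curve $(E,O)$ outside a countable set of isomorphism classes, the homomorphism
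$$E(\C)\lrar CH^{j+1}(X\times E),\qquad P\longmapsto \al\times([P]-[O])$$
has countable kernel.
\end{theorem}

The proof degenerates $E$ to a nodal cubic and recovers $\al$ as a residue in $K_1$. Degenerating an auxiliary elliptic curve is an idea of Schoen \cite{Sc} and Gabber \cite{Ga}, developed by Schreieder \cite{Sr} and by Alexandrou and Zhou \cite{Al-Zh}; their results concern torsion classes and finite coefficients. With rational coefficients, Kerr \cite{Ke} proved nonvanishing theorems for products of zero-cycles which have nonzero Hodge-theoretic invariants.

On an abelian variety, translations can take the place of the auxiliary curve. This sharpens Vial's theorem to a statement about one variety at a time. Write $CH^p_{(s)}(A)$ for the Beauville components.

\begin{theorem}\label{abelian}
Let $A$ be a complex abelian variety. Suppose that $CH^q_{(0)}(A)$ is countable for all $q\leq p$; this is so if the cycle class map is injective on these groups. Then $CH^q_{(s)}(A)=0$ for all $q\leq p$ and $s<0$.
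\end{theorem}

See Corollary \ref{nef} for the application to varieties with a nef tangent bundle. We do not prove (A) or (D) themselves, and Murre's conjectures remain open, even for abelian varieties.

The paper is arranged as follows. The results we quote are collected in \S 2. Theorem \ref{inj} is proved in \S 3 and Theorem \ref{main} in \S 4. Abelian varieties and varieties with a nef tangent bundle are taken up in \S 5.

\section{Preliminaries}

Varieties are connected, nonsingular, projective and defined over $\C$, unless we say otherwise. Chow groups and Betti cohomology have rational coefficients.

\subsection{Motives}
We use contravariant Chow motives, and write $h(X)$ for the motive of $X$.

\begin{lemma}\cite[Lemma 1]{Go-Gu}.\label{zero}
A Chow motive over $\C$ all of whose Chow groups vanish is zero.
\end{lemma}

\begin{theorem}\cite{Ja1}.\label{semisimple}
The category of motives modulo numerical equivalence is abelian and semisimple.
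\end{theorem}

In that category a tensor product $M\otimes N$ of nonzero objects is nonzero. Indeed, the evaluation $M^\vee\otimes M\to\mathbf 1$ is nonzero, hence split surjective, and so $N$ is a summand of $M^\vee\otimes M\otimes N$.

\subsection{Chow--K\"unneth decompositions}
A decomposition as in (A) is called a Chow--K\"unneth decomposition, and we put $h^i(X)=(X,\pi_i)$. The transposes ${}^t\pi_{2n-i}$ form another one. Decompositions of $X$ and $Y$ give the \textit{product decomposition}
$$\pi_l^{X\times Y}=\sum_{a+b=l}\pi_a^X\times\pi_b^Y .$$
On a curve $C$ with a base point $c$ we use $\pi_0=c\times C$, $\pi_2=C\times c$ and $\pi_1=\Delta_C-\pi_0-\pi_2$. Then $\pi_1CH^1(C)=\Pic^0(C)\otimes\Q$ and $\End h^1(C)=\End(\Pic^0(C))\otimes\Q$.

We write (B$^+$) for the part of (B) with $i>2j$, and (B$^-$) for the part with $i<j$.

\subsection{Finite dimensional motives}
A motive is finite dimensional if it is a sum $M^+\oplus M^-$, where some exterior power of $M^+$ and some symmetric power of $M^-$ vanish. Motives of abelian varieties have this property, and it passes to sums, summands and tensor products \cite{Ki}.

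\begin{proposition}\cite[Proposition 7.5]{Ki}.\label{nil}
A numerically trivial endomorphism of a finite dimensional motive is nilpotent.
\end{proposition}

Hence a morphism of finite dimensional motives is invertible as soon as it is invertible modulo numerical equivalence.

\subsection{Families of cycles}
Extension of the base field is injective on rational Chow groups \cite[Lemma 1.2]{Vi}. We also use the following spreading principle.

\begin{lemma}\cite{Bl-Sr}, \cite[\S 3.1]{Vo2}.\label{spread}
Let $\delta\in CH^p(T\times X)$, and let $\delta_x\in CH^p(X)$ be its restriction to $\{x\}\times X$. Each fibre of the map $x\mapsto\delta_x$ is a countable union of Zariski closed subsets of $T$. If $\delta_x=0$ for all $x\in T(\C)$, then $\delta$ vanishes on $U\times X$ for some dense open $U\subset T$.
\end{lemma}

\subsection{$K$-theory}
We write $K_*$ and $G_*$ for the $K$-theories of vector bundles and of coherent sheaves. They agree on a regular separated noetherian scheme. From \cite[\S 7]{Qu} we use the localization sequence and homotopy invariance for $G_*$, its $K_0$-module structure, the projection formula and flat base change. On a nonsingular projective variety over any field, the Chern character is a ring isomorphism $K_0\otimes\Q\simeq CH^*$ which commutes with pullbacks.

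\section{Exterior products with points of an elliptic curve}

Fix $X$ and $\al\neq0$ as in Theorem \ref{inj}. Both are defined over a countable algebraically closed subfield $k\subset\C$. In this section $X$ and $\al$ denote these models over $k$, and unmarked products are taken over $k$.

\subsection{The degeneration}
Let $t\in\C$ be transcendental over $k$, and let $E$ be the elliptic curve
$$y^2=x^3+x^2+t$$
with origin $O$ at infinity. Every complex elliptic curve whose $j$-invariant is not in $k$ has this form. Let $P=(x_0,y_0)\in E(\C)$ be a point with $x_0$ transcendental over $k(t)$. This excludes only countably many points, so Theorem \ref{inj} will follow if we show that $\al\times([P]-[O])\neq0$.

The elements $x_0,y_0$ are algebraically independent over $k$. Put
$$s=y_0/x_0,\qquad z=s^2-1-x_0,\qquad \kappa=k(s),\qquad R=\kappa[z]_{(z)}.$$
Then $R$ is a discrete valuation ring which contains its residue field $\kappa$, and its fraction field is $K=k(x_0,y_0)$. Since $x_0$ is a unit and $t=x_0^2z$, the element $t$ is a uniformizer.

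Let $\cE\subset\p^2_R$ be the cubic defined by the above equation. Its generic fibre is the model $E_K$ of $E$. Its special fibre is the nodal cubic
$$N:\ y^2=x^3+x^2$$
over $\kappa$; call the node $\nu$. The scheme $\cE$ is regular: it is smooth over $R$ away from $\nu$, and its equation does not lie in $(t,x,y)^2$. The points $O$ and $P$ extend to sections of the smooth locus of $\cE$, which meet $N$ in the point $O_0$ at infinity and in
$$P_0=(s^2-1,\,s(s^2-1)).$$

The normalization of $N$ is $\p^1$, with coordinate $\sigma=y/x$, and the points $\sigma=\pm1$ lie over $\nu$. The function $u=(\sigma-1)/(\sigma+1)$ identifies $N-\{\nu\}$ with $\G_m$, and
\begin{equation}\label{values}
u(O_0)=1,\qquad u(P_0)=\frac{s-1}{s+1}.
\end{equation}

\begin{lemma}\label{extend}
The restriction $K_0(X\times\cE)\to K_0(X\times E_K)$ is injective.
\end{lemma}
\begin{proof}
Both schemes are regular, so we may work with $G_0$. By localization, the kernel is the image of $G_0(X\times N)$. The pullback $G_0(X_\kappa)\to G_0(X_\kappa\times_\kappa\G_m)$ is surjective. Hence, by localization again, $G_0(X\times N)$ is generated by the classes
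$$b\boxtimes[\cO_N],\qquad b\boxtimes[\cO_\nu],\qquad b\in K_0(X_\kappa).$$
We have $X\times\cE=X_\kappa\times_\kappa\cE$, because $R$ is a $\kappa$-algebra. It therefore suffices to show that $[\cO_N]$ and $[\cO_\nu]$ vanish in $G_0(\cE)$.

The sheaf $\cO_N$ is the cokernel of the injective map $t:\cO_\cE\to\cO_\cE$, so its class is zero. Pushing forward from the normalization gives $[\cO_\nu]=[\cO_{O_0}]$. Finally $\cO_{O_0}$ is the cokernel of multiplication by $t$ on the structure sheaf of the section $O$, so this class is zero as well.
\end{proof}

\subsection{Recovering the cycle}

\begin{lemma}\label{residue}
There is a homomorphism $\rho:K_0(X\times N)\to K_0(X)$ such that
$$\rho\big(a\boxtimes([\cO_{P_0}]-[\cO_{O_0}])\big)=a\qquad\text{for all }a\in K_0(X).$$
\end{lemma}
\begin{proof}
Consider the exact sequence
$$G_1(N)\lrar G_1(N-\{\nu\})\lrar G_0(\nu).$$
The boundary of the unit $u$ can be computed on the normalization. There $u$ has a simple zero and a simple pole, both lying over $\nu$, so the boundary is zero. Choose a lift $\xi\in G_1(N)$ of $u$.

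Let $\chi:G_1(N)\to K_1(\kappa)=\kappa^*$ be the pushforward. If $i_Q$ is the inclusion of a $\kappa$-point $Q$ of $N-\{\nu\}$, then $Q$ is a Cartier divisor and $[\cO_Q]\cdot\xi=i_{Q*}i_Q^*\xi$. Hence
\begin{equation}\label{evaluate}
\chi([\cO_Q]\cdot\xi)=u(Q).
\end{equation}

Let $p:X\times N\to X_\kappa$ and $q:X\times N\to N$ be the projections; the first is proper and the second is flat. Let $\partial:G_1(X_\kappa)\to G_0(X)=K_0(X)$ be the boundary map at the place $s=1$ of $\kappa$. It is $K_0(X)$-linear. We fix its sign so that it takes an element $f\in\kappa^*$ to $\mathrm{ord}_{s=1}(f)\,[\cO_X]$. Define
$$\rho(c)=\partial\,p_*(c\cdot q^*\xi).$$
For $c=a\boxtimes e$ with $e\in K_0(N)$, the projection formula and flat base change give
$$p_*(c\cdot q^*\xi)=a\cdot\chi(e\cdot\xi).$$
If $e=[\cO_{P_0}]-[\cO_{O_0}]$, then $\chi(e\cdot\xi)=(s-1)/(s+1)$ by \eqref{values} and \eqref{evaluate}. This function has a simple zero at $s=1$, so $\rho(c)=a$.
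\end{proof}

\begin{proof}[Proof of Theorem \ref{inj}]
Suppose that $\al\times([P]-[O])$ vanishes over $\C$. Then it vanishes over $K$. Let $a\in K_0(X)\otimes\Q$ be the class with $ch(a)=\al$, and use the sections $P$ and $O$ to form
$$c=a\boxtimes([\cO_P]-[\cO_O])\in K_0(X\times\cE)\otimes\Q .$$
The restriction of $c$ to $X\times E_K$ has Chern character $\al\times([P]-[O])=0$. By Lemma \ref{extend} we get $c=0$. Now restrict $c$ to $X\times N$ and apply Lemma \ref{residue}. This gives $a=0$, contrary to $\al\neq0$.
\end{proof}

We return to varieties over $\C$.

\begin{corollary}\label{iterate}
Let $0\neq\al\in CH^j(X)$ and $r\geq1$. There is a product $A$ of $r$ elliptic curves with the following property. As $\beta$ runs over the algebraically trivial classes in $\pi_rCH^r(A)$, the product $\al\times\beta$ takes uncountably many values.
\end{corollary}
\begin{proof}
Apply Theorem \ref{inj} $r$ times, with $\beta=([P_1]-[O])\times\dots\times([P_r]-[O])$.
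\end{proof}

\section{The implications among Murre's conjectures}

\subsection{Vanishing for $i>2j$}
The next statement concerns one variety with one decomposition, and assumes nothing about other varieties.

\begin{proposition}\label{upper}
Let $X$ be given with a Chow--K\"unneth decomposition, and suppose that $\pi_{2j+r}CH^j(X)\neq0$ for some $r\geq1$. Put $q=j+r$. Then there is a product $A$ of $r$ elliptic curves such that:

a) for the product decomposition, $\pi_{2q}CH^q(X\times A)$ contains uncountably many algebraically trivial classes;

b) the variety $Z=X\times A\times\p^j$ has two Chow--K\"unneth decompositions which define different subgroups $F^1CH^q(Z)$.

Thus {\rm (D)} and {\rm (R)} fail on $X\times A$, and {\rm (C$_1$)} fails on $Z$.
\end{proposition}
\begin{proof}
Take $0\neq\al\in\pi_{2j+r}CH^j(X)$, and take $A$ as in Corollary \ref{iterate}. The classes $\al\times\beta$ are fixed by $\pi^X_{2j+r}\times\pi^A_r$, which is a summand of $\pi_{2q}$. This proves a).

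For b), fix $\beta$ with $\al\times\beta\neq0$ and give $Z$ the product decomposition. Consider the classes
$$\gamma=[X]\times\beta\times[\mathrm{pt}],\qquad \gamma'=\al\times\beta\times[\p^j]$$
in $CH^q(Z)$. We have $\pi_{2q-r}\gamma=\gamma$ and $\pi_{2q}\gamma'=\gamma'\neq0$. Choose a point $x\in X$. The operation
$$c\longmapsto \al\times pr_{A*}\big(c|_{\{x\}\times A\times\p^j}\big)\times[\p^j]$$
is given by a correspondence $g\in\End h(Z)$, and $g\gamma=\gamma'$.

Put $f=\pi_{2q}\circ g\circ\pi_{2q-r}$. Then $f\gamma=\gamma'$ and $f\circ f=0$. Also $f$ is homologically trivial, because $g$ preserves the cohomological degree. So the projectors
$$\pi'_l=(1+f)\circ\pi_l\circ(1-f)$$
form a second Chow--K\"unneth decomposition, in which $\pi'_{2q}=\pi_{2q}-f$. We find $\pi_{2q}\gamma=0$, whereas $\pi'_{2q}\gamma=-\gamma'\neq0$.
\end{proof}

\subsection{Finite dimensionality}
To obtain (B$^-$) we pass through finite dimensionality and the motivic Hard Lefschetz theorem.

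\begin{lemma}\label{fd}
Assume {\rm (A)} and {\rm (B$^+$)} for all varieties. Then $h(X)$ is finite dimensional for every $X$.
\end{lemma}
\begin{proof}
Let $Y$ have dimension $m$, and let $(Y,e)$ be a summand of some $h^i(Y)$ with zero cohomology. We claim that $e=0$. In the product decomposition of $Y\times\p^1$, the projector $e'=e\times\pi_0^{\p^1}$ is a homologically trivial summand of $\pi_i$. Replacing $\pi_i$ by $\pi_i-e'$ and $\pi_{2m+2}$ by $\pi_{2m+2}+e'$ gives another Chow--K\"unneth decomposition. By (B$^+$), the projector $e'$ annihilates $CH^j(Y\times\p^1)$ for $j\leq m$. Since $(Y\times\p^1,e')\simeq(Y,e)$, all Chow groups of $(Y,e)$ vanish, and the claim follows from Lemma \ref{zero}.

Let $b=\dim H^i(X)$. Take the $(b+1)$-st exterior power of $h^i(X)$ if $i$ is even, and the $(b+1)$-st symmetric power if $i$ is odd. This is a summand of $h^{i(b+1)}(X^{b+1})$ with zero cohomology, so it vanishes by the claim.
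\end{proof}

\subsection{The Hard Lefschetz theorem and vanishing for $i<j$}
The following lemma uses the description of cycles on the fibre square of a linear system, a method due to Voisin \cite{Vo1}.

\begin{lemma}\label{section}
Assume {\rm (A)} for all varieties. Let $Z$ have dimension $m\geq2$ and let $L$ be an ample line bundle on $Z$. Then there is a cycle $\Gamma\in CH^{m-1}(Z\times Z)$ such that $\Gamma_*(L\cup v)=v$ for all $v\in H^l(Z)$ with $l\leq m-2$.
\end{lemma}
\begin{proof}
We may replace $L$ by a multiple. The middle Betti number of a smooth member of $|dL|$ tends to infinity with $d$. So we may assume that $L$ is very ample and that, for a smooth member $\iota:Y\hookrightarrow Z$ of $|L|$, the map $\iota_*$ has a nonzero kernel on $H^{m-1}(Y)$.

Define $(Z,L)$ over a countable algebraically closed field $k\subset\C$. Let $K$ be the function field of $|L|$ over $k$, and $Y_K$ the generic member. Embed $K$ in $\C$ over $k$, and let $Y$ be the resulting complex variety. By (A), the projector $\varpi$ of $H^*(Y)$ onto the degrees $\leq m-2$ is algebraic. It is even the class of a cycle defined over $K$: specialize a representing cycle to a finite Galois extension of $K$ and average its conjugates, using that the $\ell$-adic K\"unneth components are Galois invariant (see \cite[Proposition 1.7]{Vi}).

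The variety of triples $(x,y,D)$ with $x\neq y$ and $x,y\in D\in|L|$ is a projective bundle over $Z\times Z-\Delta_Z$. Its tautological class is pulled back from $|L|$, and so vanishes on the generic fibre over $|L|$. By the projective bundle formula, the restriction
$$CH^*(Z_k\times Z_k)\lrar CH^*(Y_K\times Y_K-\Delta)$$
is surjective. By localization we can write, in cohomology,
$$\varpi=(\iota\times\iota)^*\Gamma+c\,\Delta_Y,\qquad \Gamma\in CH^{m-1}(Z\times Z),\quad c\in\Q .$$
The first term acts as $\iota^*\Gamma_*\iota_*$. Applying both sides to a nonzero element of the kernel of $\iota_*$ on $H^{m-1}(Y)$ gives $c=0$. For $v\in H^l(Z)$ with $l\leq m-2$ we then have
$$\iota^*v=\varpi(\iota^*v)=\iota^*\Gamma_*(L\cup v),$$
and $\iota^*$ is injective in this degree by the weak Lefschetz theorem.
\end{proof}

\begin{proposition}\label{hard}
Assume {\rm (A)} for all varieties. Let $X$ have dimension $n$ and a finite dimensional motive, and let $L$ be the Lefschetz operator of an ample line bundle. Then, for every Chow--K\"unneth decomposition and every $i\leq n$, the morphism
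$$\lambda_i=\pi_{2n-i}\circ L^{n-i}\circ\pi_i:\ h^i(X)\lrar h^{2n-i}(X)(n-i)$$
is an isomorphism, and {\rm (B$^-$)} holds for $X$.
\end{proposition}
\begin{proof}
We may suppose $i<n$. By Proposition \ref{nil} it is enough to invert $\lambda_i$ modulo numerical equivalence. We work in the semisimple category of Theorem \ref{semisimple} and omit Tate twists. There $L$ maps $h^l(X)$ to $h^{l+2}(X)$. By Lemma \ref{section} for $Z=X\times X$, the operator $L\otimes1+1\otimes L$ is a monomorphism on $h^l(X\times X)$ for $l\leq 2n-2$.

Suppose that the kernel $M$ of $\lambda_i$ is nonzero. Let $e$ be the largest integer such that $L^e$ is nonzero on $M$; then $0\leq e\leq n-i-1$. Consider
$$\phi=\sum_{a=0}^e(-1)^aL^a\otimes L^{e-a}:\ M\otimes M\lrar h^{2i+2e}(X\times X).$$
Its component in $h^i(X)\otimes h^{i+2e}(X)$ has image $M\otimes L^eM\neq0$, so $\phi\neq0$. On the other hand, on $M\otimes M$ we have
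$$(L\otimes1+1\otimes L)\circ\phi=1\otimes L^{e+1}+(-1)^eL^{e+1}\otimes1=0 .$$
This is a contradiction, since $2i+2e\leq 2n-2$. So $\lambda_i$ is a monomorphism. It is numerically equivalent to its own transpose, so it is also an epimorphism, and hence an isomorphism.

We return to Chow motives. For $i\leq n$, the isomorphism $\lambda_i$ embeds $\pi_iCH^j(X)$ in $CH^{j+n-i}(X)$, which is zero if $j>i$. For $n<i<j$, the group $CH^j(X)$ is itself zero.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
By Proposition \ref{upper}, each of (D), (R) and (C$_1$) implies (B$^+$). By Lemma \ref{fd} and Proposition \ref{hard}, (B$^+$) implies (B$^-$), and hence (B). Clearly (C) implies (C$_1$). Four implications remain. The arguments for the first three are familiar (compare \cite{Ja2}, \cite{Vi}), and we include them for completeness.

\textit{(B) implies (C).} Let $\{\pi_b\}$ and $\{\pi'_a\}$ be two decompositions of $X$, with filtrations $F$ and $F'$. The cycle $\pi'_a\circ\pi_b\in CH^n(X\times X)$ is fixed by ${}^t\pi_b\times\pi'_a$. This projector has degree $2n-b+a$ in a product decomposition of $X\times X$. So (B) gives $\pi'_a\circ\pi_b=0$ for $a>b$. By (B) again,
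$$F^rCH^j(X)=\bigoplus_{b\leq 2j-r}\pi_bCH^j(X).$$
This group is annihilated by $\pi'_a$ for $a>2j-r$. Thus $F^r\subset F'^r$, and equality follows by symmetry.

\textit{(B) implies (R).} An algebraically trivial class in $CH^j(X)$ has the form $\Gamma_*D$, where $C$ is a curve, $\Gamma\in CH^j(C\times X)$ and $D\in\pi^C_1CH^1(C)$. The cycle $\pi_{2j}\circ\Gamma\circ\pi_1^C$ lies in $\pi_{2j+1}CH^j(C\times X)$, which is zero by (B). So $\pi_{2j}CH^j(X)$ is a quotient of the group of cycles modulo algebraic equivalence, and the latter is countable.

\textit{(D) implies (E).} Let $\Gamma_*D$ be as above. Suppose that it is fixed by $\pi_{2j-1}$ and has zero Abel--Jacobi image. We may assume that $\Gamma=\pi_{2j-1}\circ\Gamma\circ\pi_1^C$. The kernel of $\Gamma_*$ on $H^1(C)$ is a Hodge substructure, so it is the image of a projector $e\in\End h^1(C)$. The kernel of the induced map
$$\Pic^0(C)\otimes\Q\lrar J^{2j-1}(X)\otimes\Q$$
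to the intermediate Jacobian is then also the image of $e$. Hence $D=eD$. The cycle $\Gamma\circ e$ is homologically trivial and lies in $\pi_{2j}CH^j(C\times X)$. It vanishes by (D), and so $\Gamma_*D=0$.

\textit{(E) implies (D).} The kernel of $\pi_{2j}$ on $CH^j(X)$ always consists of homologically trivial classes. So it suffices to show that a homologically trivial $\al\in\pi_{2j}CH^j(X)$ is zero. For any elliptic curve $E$ and point $P$, the class $\al\times([P]-[O])$ is algebraically trivial and lies in $\pi_{2j+1}CH^{j+1}(X\times E)$. It is the image of $[P]-[O]$ under the homologically trivial correspondence $\al\times\Delta_E$, so its Abel--Jacobi image is zero. By (E) the class vanishes, and Theorem \ref{inj} gives $\al=0$. \qed

\section{Abelian varieties and varieties with a nef tangent bundle}

\subsection{Beauville's conjectures}
Let $A$ be an abelian variety of dimension $g$, with addition $m:A\times A\to A$. We use the projectors of Deninger and Murre \cite{De-Mu}. They satisfy $[a]^*\circ\pi_i=a^i\pi_i$ for every integer $a$, and
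$$CH^p_{(s)}(A)=\pi_{2p-s}CH^p(A).$$
By K\"unnemann \cite{Ku}, a symmetric ample line bundle $L$ induces an isomorphism $L^{g-1}:h^1(A)\to h^{2g-1}(A)(g-1)$.

Let $\al\in CH^p_{(s)}(A)$ and suppose that $w=2p-s$ is positive. Put
$$\delta=(\pi_1\times\pi_{w-1})_*\,m^*\al\in CH^p(A\times A).$$
Its restriction $\delta_x$ to $\{x\}\times A$ lies in $CH^p_{(s+1)}(A)$. It is the part of the translate of $\al$ by $x$ which is linear in $x$.

\begin{lemma}\label{translate}
If $\delta_x$ takes only countably many values as $x$ runs over $A(\C)$, then $\al$ lies in $\Pic^0(A)\cdot CH^{p-1}_{(s-1)}(A)$.
\end{lemma}
\begin{proof}
Since $([a]\times[a])^*m^*\al=a^wm^*\al$, we have
$$m^*\al=\sum_i\delta^{(i)},\qquad \delta^{(i)}=(\pi_i\times\pi_{w-i})_*m^*\al .$$
Pulling back along $x\mapsto(ax,x)$ gives $(a+1)^w\al=\sum_ia^i\Delta^*\delta^{(i)}$ for all $a$, where $\Delta$ is the diagonal map. The coefficients of $a$ give
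\begin{equation}\label{euler}
\Delta^*\delta=w\,\al .
\end{equation}

The variety $A$ is not a countable union of proper closed subsets. So $\delta_x$ is independent of $x$, by Lemma \ref{spread}. The relation $([2]\times1)^*\delta=2\delta$ shows that $\delta_0=0$. Hence $\delta_x=0$ for all $x$.

Let $\iota:C\hookrightarrow A$ be a smooth curve which is a complete intersection of members of a symmetric very ample system $|L|$. By Lemma \ref{spread} and localization,
$$(\iota\times1)^*\delta=\sum_l[c_l]\times\gamma_l,\qquad c_l\in C,\quad\gamma_l\in CH^{p-1}(A).$$
Since $\iota_*\iota^*=L^{g-1}$, K\"unnemann's theorem gives a morphism $r:h(C)\to h^1(A)$ with $r\circ\iota^*\circ\pi_1=\pi_1$. Applying $r\times\pi_{w-1}$ we obtain
$$\delta=\sum_l r[c_l]\times\pi_{w-1}\gamma_l .$$
Here $r[c_l]\in\pi_1CH^1(A)=\Pic^0(A)\otimes\Q$ and $\pi_{w-1}\gamma_l\in CH^{p-1}_{(s-1)}(A)$. Now use \eqref{euler}.
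\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
We use induction on $q$, the case $q=0$ being clear. For fixed $q$ we use descending induction on $s\leq-1$. The group $CH^q_{(s+1)}(A)$ is countable, by hypothesis if $s=-1$ and by induction otherwise. So Lemma \ref{translate} applies to every $\al\in CH^q_{(s)}(A)$. Since $CH^{q-1}_{(s-1)}(A)=0$, we get $\al=0$.
\end{proof}

\subsection{Varieties with a nef tangent bundle}

\begin{corollary}\label{nef}
Suppose that $h(X)$ is a summand of a sum of Tate twists of $h(A)$, for an abelian variety $A$. If the cycle class map is injective on $CH^*_{(0)}(A)$, then $X$ satisfies {\rm (A)}, {\rm (B)} and {\rm (D)}. If moreover $CH^*_{(0)}(A\times A)$ is countable, then $X$ also satisfies {\rm (C)}.
\end{corollary}
\begin{proof}
By Theorem \ref{abelian}, the variety $A$ satisfies (B$^+$) and (D). A summand of a finite dimensional motive with (A), (B$^+$) and (D) has the same properties, for all of its decompositions \cite[Proposition 2.7]{Vi}. This applies to $h(X)$.

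Homological and numerical equivalence agree on abelian varieties \cite{Lie}. So the morphisms $\lambda_i$, which are isomorphisms on cohomology, are invertible by Theorem \ref{semisimple} and Proposition \ref{nil}. This gives (B$^-$) as in Proposition \ref{hard}. Under the last hypothesis, Theorem \ref{abelian} gives (B$^+$) for $A\times A$, and hence for $X\times X$. Then (C) follows as in \S\ref{proofmain}.
\end{proof}

If $X$ has a nef tangent bundle, then a finite \'etale cover of $X$ is smooth over an abelian variety $A$, with Fano fibres whose tangent bundles are nef \cite{DPS}. The hypothesis on $h(X)$ in Corollary \ref{nef} holds if $\dim X\leq3$, by \cite{Iy1}. More generally it holds, after replacing $A$ by a finite \'etale cover, whenever the fibres are rational homogeneous \cite{Iy2}. A proof that they always are has been announced in \cite{Li}; we have not used it.

\subsection{Remarks on the choice of projectors}\label{remarks}
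In Theorem \ref{main} it is not necessary to assume (D) for every decomposition. Choose one decomposition for each variety, and assume (D) only for products of the chosen decompositions and their transposes. Suppose that $Y$ has dimension $m$ and carries such a product decomposition. The projector of a summand of $h^i(Y)$ with zero cohomology is a homologically trivial element of $\pi_{2m}CH^m(Y\times Y)$, so it vanishes. As in Lemma \ref{fd}, all motives are then finite dimensional, and (D) holds for every decomposition by \cite[Proposition 2.7]{Vi}.

We do not know whether, conversely, (B) implies (D). By Theorem \ref{main}, the group of classes in $\pi_{2j}CH^j(X)$ which violate (D) is at most countable if (A) and (B) hold.

\end{document}
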